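\documentclass[12pt,a4paper]{amsart}
\usepackage{amssymb}

\newtheorem{teor}{Theorem}[section]
\newtheorem{cor}[teor]{Corollary}
\newtheorem{prop}[teor]{Proposition}

\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\PP}{\mathbb P}
\newcommand{\M}{\mathcal M}

\begin{document}

\title[Undecidability of the Metric Classification]{Undecidability of the Metric Classification of Complex Hypersurfaces with Isolated Singularities}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that no algorithm decides whether two isolated complex hypersurface singularities of a given dimension $n\geqslant3$ are bi-Lipschitz equivalent. This holds for inner, outer and ambient equivalence. For $n\geqslant5$ it holds even for semi-weighted homogeneous singularities with the same principal part, which belong to one topologically trivial family. Ambient equivalence is undecidable already for surfaces in $\C^3$.
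\end{abstract}

\maketitle

\section{Introduction}

A theorem of Mostowski \cite{Mo} says that the germs of complex hypersurfaces of given dimension and degree fall into finitely many bi-Lipschitz classes. Thus the metric classification of singularities has no moduli, and one expects to describe it by discrete invariants. For plane curves this was done by Pham and Teissier \cite{PT} (see also \cite{NP1}): the Puiseux exponents and the intersection numbers of the branches form a complete invariant.

Birbrair and Fernandes \cite{BF} discovered that an isolated singularity of a complex surface need not be metrically conic. With Neumann \cite{BFN}, they showed that its inner geometry can change in a topologically trivial family. This work led to the classification of normal surface germs, with respect to the inner metric, by Birbrair, Neumann and Pichon \cite{BNP}. Their complete invariant consists of the topology and a finite list of numerical data. Cherik \cite{Ch} has extended it to nonisolated surface singularities.

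Is there a classification of this kind in higher dimension? At the least, such a classification should allow us to tell from two equations whether the singularities are equivalent.

We show that this is impossible, starting from the first dimension not covered by \cite{BNP}. Given a computer program and $n\geqslant3$, we write down two isolated hypersurface singularities in $\C^{n+1}$. If the program halts, a bi-Lipschitz homeomorphism of the ambient space takes one to the other. If it does not halt, they are not even equivalent for the inner metric (Theorem \ref{main1}). So \emph{inner, outer and ambient equivalence are all undecidable, and none of them has a computable complete invariant.} In contrast, analytic equivalence of these singularities is decidable, by finite determinacy.

For real semialgebraic germs, undecidability follows at once from Markov's theorem on manifolds \cite{Ma}, by taking cones. There it is only a reflection of topology. Our second result shows that for complex hypersurfaces the difficulty remains when the topology is known. For $n\geqslant5$ the two germs can be taken to be deformations of \emph{the same weighted homogeneous isolated singularity} by terms of higher weight (Theorem \ref{main2}). They then lie in one $\mu$-constant family and have the same embedded topological type, whether or not the program halts.

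The proofs go as follows. In Section 3 we encode the program by a graph on the odd integers, following an idea of Conway \cite{Co}, and we encode the graph by two plane curves which differ in one line. In Section 4 a finite component of the graph tells us how to braid the lines so as to move one curve to the other by a Lipschitz vector field. Conversely, any homeomorphism gives winding numbers which single out a finite component. In Section 5 we show that the inner metric determines the topology of a reduced tangent cone. The main theorems are proved in Section 6. In Section 7 we treat the ambient equivalence of surfaces in $\C^3$, and we show that its Lipschitz constants have no computable bound. We make no claim about the outer equivalence of surfaces, and our homeomorphisms are not claimed to be semialgebraic.

Several ingredients have a history. The passage from a projective curve to a superisolated singularity is due to Luengo \cite{Lu}; Neumann and Pichon \cite{NP2} used it in Lipschitz geometry, absorbing units by a radial rescaling as we do. The family in Theorem \ref{main2} is modelled on those of Brian\c con and Speder \cite{BS} and Fern\'andez de Bobadilla \cite{Bo}. Our corrections of vector fields are of Kuo type (compare \cite{FR}). A related undecidability theorem, for braid factorizations which need not come from algebraic curves, is due to Liberman and Teicher \cite{LT}.

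\section{Definitions and Notations}

Let $X,X'\subset\C^{n+1}$ be algebraic hypersurfaces containing $0$. The \emph{outer metric} of $X$ is the Euclidean distance. The \emph{inner metric} $d_X$ is the induced length metric. The germs at $0$ are \emph{inner} (\emph{outer}) \emph{equivalent} if there is a homeomorphism $(X,0)\to(X',0)$ which is bi-Lipschitz for the inner (outer) metrics. They are \emph{ambient equivalent} if a bi-Lipschitz homeomorphism of $(\C^{n+1},0)$ takes $X$ to $X'$. Ambient equivalence implies outer equivalence, which implies inner equivalence.

The inputs of our decision problems are polynomials with algebraic coefficients. Cyclotomic coefficients will suffice. We use Tarski's theorem that first order statements about the real numbers, with algebraic parameters, are decidable. We also use that a homeomorphism between complex algebraic sets maps irreducible components onto irreducible components \cite[Lemma A.8]{GL}.

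A vector field $\eta$ is a map with values in $\C^{n+1}$, possibly depending on $t\in[0,1]$. We write $\eta f$ for the real differential of a complex valued function $f$ applied to $\eta$.

\begin{prop}\label{flow}
Let $B$ be a ball centered at $0$ and let $f_t(p)$ be of class $C^1$ on $[0,1]\times B$. Let $\eta$ be a continuous vector field on $[0,1]\times B$, uniformly Lipschitz in $p$ and vanishing at $p=0$. If $|(\partial_t+\eta)f_t|\leqslant c|f_t|$ for a constant $c$, then the germs $\{f_0=0\}$ and $\{f_1=0\}$ are ambient equivalent.
\end{prop}

\begin{proof}
By Gronwall's inequality, the flow of $\eta$ is defined and bi-Lipschitz near $0$, and along each trajectory $f_t$ vanishes always or never.
\end{proof}

\section{Counter Machines and Plane Curves}

A \emph{machine} $\M$ has states $1,\dots,h$ and two counters holding nonnegative integers. Each state is either final or carries one instruction about one of the counters. The instruction is either ``add $1$ and go to state $i'$'', or ``if the counter is positive, subtract $1$ and go to $i'$; otherwise go to $i''$''. The machine \emph{halts} if it reaches a final state when started in state $1$ with both counters zero. By a theorem of Minsky \cite[Chapter 14]{Mi}, no algorithm decides whether a given machine halts.

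A \emph{system} consists of an even integer $N>0$, pairwise distinct odd integers $a_1,b_1,\dots,a_K,b_K\geqslant3$, and for each $k$ a set $\Omega_k$ of odd common multiples of $a_k$ and $b_k$ such that $\Omega_k+N=\Omega_k$. Its \emph{graph} $\Gamma$ has two vertices $v_L$, $v_R$ for each odd integer $v$. For each $k$ and $m\in\Omega_k$, an edge joins $(m/a_k)_L$ to $(m/b_k)_R$.

\begin{prop}\label{graph}
From $\M$ one can compute a system such that:
\begin{enumerate}
\item if $\M$ halts, the component of $1_L$ in $\Gamma$ is finite and contains no other vertex $v_L$ with $v\equiv1\pmod N$;
\item if the component of some $v_L$ with $v\equiv1\pmod N$ is finite, then $\M$ halts.
\end{enumerate}
\end{prop}

\begin{proof}
Attach the primes $3$ and $5$ to the counters, and distinct primes $p_i>7$ to the states. Put $\Pi=3\cdot5\cdot7\,p_1\cdots p_h$. We define a partial map $\varphi$ on the odd integers. If $v$ is prime to $\Pi$, let $\varphi(v)=7p_1v$. Suppose that $p_i$ is the only state prime dividing $v$, and that state $i$ carries an instruction about the counter with prime $q$. For an addition, let $\varphi(v)=7qp_{i'}v/p_i$. For a test, let $\varphi(v)=7p_{i'}v/(qp_i)$ if $q\mid v$, and $\varphi(v)=7p_{i''}v/p_i$ otherwise. In all other cases $\varphi(v)$ is undefined.

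If $v$ is prime to $\Pi$, its iterates are the numbers $v\,7^j3^{c_1}5^{c_2}p_i$, where $(i,c_1,c_2)$ is the $j$-th configuration of $\M$. So its forward orbit is finite exactly when $\M$ halts. In the graph with edges $\{v,\varphi(v)\}$, a vertex with a finite forward orbit has a finite component. Indeed, the component consists of the iterated preimages of the last term of the orbit; each integer has finitely many preimages; and taking a preimage lowers the exponent of $7$.

Now join $v_L$ to $(3v)_R$ for all odd $v$, and to $(3\varphi(v))_R$ whenever $\varphi(v)$ is defined. The left vertices of a component of this locally finite graph form a component of the previous graph. The edges come in finitely many families $\{v_L,(\lambda_kv)_R\}$, $v\in R_k$, where $R_k$ is a periodic set and $\lambda_k\ne1$ is a quotient of positive odd integers. Write $\lambda_k=a_k/b_k$, multiplying numerators and denominators by odd numbers to make them all distinct and at least $3$. Let $\Omega_k=a_kR_k$, and let $N$ be a multiple of $2\Pi$ and of periods of all the $\Omega_k$.

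An integer $v\equiv1\pmod N$ is prime to $\Pi$. The left vertices in the component of $1_L$ are positive products of primes dividing $\Pi$. Both assertions follow.
\end{proof}

Fix this system. Write $\zeta^\sigma=\exp(2\pi i\sigma/N)$ for $\sigma\in\C$, and put
$$S=\{\zeta^v : v\text{ odd}\},\qquad S_k=\{\zeta^m : m\in\Omega_k\}\subset S.$$
Note that $1\notin S$ and that $S$ is stable under odd powers. Let $r_1,\dots,r_K$ be distinct odd primes, $R=2\max r_k$, and let $\kappa\in(0,1/2)$ be rational. Put
$$q_\pm=\kappa\bigl(1\mp\sqrt{1-1/\zeta}\,\bigr),$$
with the principal square root. Consider the following curves in $\PP^1\times\PP^1$:
\begin{enumerate}
\item[(a)] the \emph{boundary lines} $x=0$, $x=\infty$, $y=0$, $y=\infty$;
\item[(b)] the \emph{fences} $x=\omega$ and $x=2\omega$ for $\omega\in S$, and $y=r_k\omega$ for $\omega\in S_k$;
\item[(c)] the curves $A_k: y=r_kx^{a_k}$ and $B_k: y=r_k(x/2)^{b_k}$;
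\item[(d)] the curve $Q: (1-y/\kappa)^2=1-x/\zeta$;
\item[(e)] the \emph{mobile lines} $x=1$, $x=2$, $y=r_k$ and $y=q_\pm$.
\end{enumerate}
There are two configurations, one for each sign. They differ only in the last line, which passes through one of the two points $P_\pm=(1,q_\pm)$ of $Q\cap\{x=1\}$. We call the lines $x=\mathrm{const}$ \emph{vertical} and the lines $y=\mathrm{const}$ \emph{horizontal}. Take $\kappa$ so small that:
\begin{enumerate}
\item[(K1)] in the region $0<|y|\leqslant3\kappa$ the curves (c) are pairwise disjoint and satisfy $|x|<1/2$;
\item[(K2)] the points of $Q$ with $2\leqslant|y|\leqslant R$ satisfy $|x|>3$ and lie on no curve (c).
\end{enumerate}

Next choose integers $x_0,y_0<-R$ as follows. The lines $x=x_0$ and $y=y_0$ meet the union of (a)--(d) transversally at smooth points, and $(x_0,y_0)$ is not in this union. Moreover the curves (c), (d) meet $y=y_0$ only in $|x|>3$, and meet $x=x_0$ only in $|y|>R$. Any sufficiently negative $x_0,y_0$ with $(x_0,y_0)$ outside the union will do. All these conditions are decidable, so $\kappa,x_0,y_0$ can be found by search.

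The formulas
$$x=x_0+z_0/z_1,\qquad y=y_0+z_0/z_2$$
define a birational morphism $\psi\colon\PP^2-\{P_v,P_h\}\to\PP^1\times\PP^1$, where $P_v=[0:0:1]$ and $P_h=[0:1:0]$. It contracts the line $z_0=0$ to $(x_0,y_0)$. Its inverse contracts $y=y_0$ to $P_v$ and $x=x_0$ to $P_h$.

Let $C_\pm\subset\PP^2$ be the strict transforms of the two configurations. We keep the names of the components. Vertical lines become lines through $P_v$, and horizontal lines become lines through $P_h$. Both points are \emph{ordinary} singular points of $C_\pm$: their branches are smooth with distinct tangents. The curves $A_k$, $B_k$ have $a_k$, $b_k$ branches at $P_v$, and $Q$ has two branches at $P_h$. The individual components have no other singularities.

Let $F_\pm(z)$ be the reduced homogeneous equations of $C_\pm$, let $D\geqslant3$ be their common degree, and put
$$Z_\pm=\{z\in\C^3 : F_\pm(z)=0\}.$$
A form $G(z)$ of degree $d\geqslant2$ is \emph{admissible} if it defines a smooth curve which meets each of $C_+$, $C_-$ transversally at smooth points. By Bertini's theorem, such a form with integer coefficients exists in every degree $d\geqslant2$. It can be found by search.

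\section{Isotopies and Winding Numbers}

Let $E_z$ be the Euler vector field of $\C^3$. If a differentiable function satisfies $F(\lambda z)=\lambda^DF(z)$ for all $\lambda\in\C^*$, we call it \emph{homogeneous of degree $D$}. Then $(cE_z)F=cDF$ for every $c\in\C$, even if $F$ is not holomorphic.

\begin{prop}\label{isotopy}
Suppose that $\M$ halts, and let $G$ be admissible of degree $d$. Then on $[0,1]\times(\C^3-\{0\})$ there exist smooth functions $F_t$, $G_t$, homogeneous of degrees $D$, $d$, with
$$F_0=F_+,\qquad F_1=F_-,\qquad G_0=G_1=G,$$
and a vector field $\xi$ and a function $\alpha$, both locally Lipschitz and homogeneous of degrees $1$ and $0$, such that
$$(\partial_t+\xi)F_t=\alpha F_t,\qquad(\partial_t+\xi)G_t=0.$$
Moreover $\alpha$ vanishes on a neighborhood of $\{G_t=0\}$.
\end{prop}

\begin{proof}
\noindent{\tt Step 1. Loops.} For odd $v$, let $\ell_v$ be a loop in $\C$ which goes from $0$ to $v-1$ in the upper half-plane, then to $v+1$ in the lower half-plane, and returns to $0$ in the upper half-plane. For a finite set $\Sigma$ of odd integers, let $\ell_\Sigma$ be the product of the $\ell_v$, $v\in\Sigma$, in increasing order, smoothly parametrized by $[0,1]$.

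Let $\Sigma_L$, $\Sigma_R$ be the sets of left and right vertices of the component of $1_L$. They are finite by Proposition \ref{graph}. Put $\sigma_L=\ell_{\Sigma_L}$ and $\sigma_R=\ell_{\Sigma_R}$. Since $\Omega_k\subset a_k\Z$, the dilated loop $a_k\ell_v$ is homotopic in $\C-\Omega_k$ to $\ell_{a_kv}$ if $a_kv\in\Omega_k$, and is null-homotopic otherwise. The same holds for $b_k$. Since we took a component of $\Gamma$,
$$a_k\Sigma_L\cap\Omega_k=b_k\Sigma_R\cap\Omega_k.$$
Hence there is a smooth homotopy $\sigma_k(t,\tau)$ of loops based at $0$ in $\C-\Omega_k$, from $a_k\sigma_L$ at $\tau=0$ to $b_k\sigma_R$ at $\tau=1$. Multiplying all imaginary parts by one small positive number, we make these loops and homotopies as close to the real axis as we wish.

Put $\gamma_L=\zeta^{\sigma_L}$ and $\gamma_R=\zeta^{\sigma_R}$. These loops are based at $1$ and have modulus close to $1$. Since $\sigma_L,\sigma_R$ meet the real axis only at even integers,
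\begin{equation}\label{avoid}
\gamma_L(t)^a\notin S,\qquad\gamma_R(t)^a\notin S\qquad\text{for all integers }a\geqslant1.
\end{equation}
The function $1-\zeta^{\sigma-1}$ has simple zeros exactly at $1+N\Z$. By Proposition \ref{graph}(1), the loop $1-\gamma_L/\zeta$ therefore winds once around $0$. So the continuous determination of
$$q(t)=\kappa\bigl(1-\sqrt{1-\gamma_L(t)/\zeta}\,\bigr)$$
which starts at $q_+$ ends at $q_-$. It satisfies $0<|q(t)|\leqslant3\kappa$.

\medskip
\noindent{\tt Step 2. Moving the curve.} On the set $|y|=r_k$, the curves $A_j$ and $B_j$ satisfy respectively
\begin{equation}\label{moduli}
|x|=(r_k/r_j)^{1/a_j},\qquad|x|=2(r_k/r_j)^{1/b_j}.
\end{equation}
For fixed $k$ these $2K$ numbers are distinct, by unique factorization. For $j=k$ they are $1$ and $2$. Choose a closed interval $J\subset(1,2)$ containing none of them, for any $k$. Choose a smooth function $\chi$ with values in $[0,1]$, equal to $0$ to the left of $J$ and to $1$ to the right of $J$. Put $\phi_k(t,x)=\zeta^{\sigma_k(t,\chi(|x|))}$.

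At time $t$, keep (a)--(d) fixed and replace the mobile lines by
$$x=\gamma_L(t),\qquad x=2\gamma_R(t),\qquad y=r_k\phi_k(t,x),\qquad y=q(t).$$
They are holomorphic lines except for the \emph{bent parts}, which are the parts of the curves $y=r_k\phi_k$ with $|x|\in J$. Distinct vertical lines stay disjoint by \eqref{avoid}. Distinct horizontal ones stay disjoint because $\phi_k\notin S_k$. By the choice of $J$ and (K2), the bent parts meet no other component. All crossings on mobile lines are transversal: the curves (c) are tangent to vertical or horizontal lines only on the boundary, and the only finite such tangent of $Q$ is $x=\zeta$.

We claim that the only points on a mobile line and on two further components are the ordinary triple points
$$(\gamma_L,r_k\gamma_L^{a_k})\in A_k,\qquad(2\gamma_R,r_k\gamma_R^{b_k})\in B_k,\qquad(\gamma_L,q)\in Q.$$
On $y=q$ this follows from (K1), since this line meets $Q$ only once. On $y=r_k\phi_k$, by \eqref{moduli} and (K2), the only other possibility is a point of $A_k$ on a fence $x=\omega$, or of $B_k$ on a fence $x=2\omega$. Then $\gamma_L^{a_k}$ or $\gamma_R^{b_k}$ would be an odd power of $\omega\in S$, contrary to \eqref{avoid}. On $x=\gamma_L$, the curves (c) have $|y|$ close to the distinct numbers $r_k$, $r_k2^{-b_k}$, which exceed $3\kappa$, and the two points of $Q$ have $0<|y|\leqslant3\kappa$. None of these points lies on a horizontal fence, by \eqref{avoid}. The line $x=2\gamma_R$ is treated in the same way, with the numbers $r_k2^{a_k}$, $r_k$. This proves the claim.

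Let $C_t\subset\PP^2$ be the resulting curves. By the choice of $x_0,y_0$, they are holomorphic near $P_v$ and $P_h$, with ordinary singular points there. An equation of the $k$-th bent line is
$$z_0+(y_0-r_k\phi_k)z_2=0.$$
The coefficient $\phi_k$ is smooth on $[0,1]\times(\PP^2-\{P_v\})$. Near $P_v$, where $|y|>R$, we interpolate it with $\phi_k(t,0)$ by a bump function. This makes it smooth everywhere and does not change the zero set. Let $F_t$ be the product of the equations of all components, normalized so that $F_0=F_+$ and $F_1=F_-$.

\medskip
\noindent{\tt Step 3. The forms $G_t$.} The bent parts and the singular points of all the $C_t$, other than $P_v$ and $P_h$, lie in a compact subset of $\{z_0\neq0\}$. Take $d$ distinct lines $z_1+z_2=cz_0$, with $c$ large and generic. They avoid this compact set and $P_v$, $P_h$, they are transversal to every $C_t$, and their common point lies on no $C_t$. By compactness, a nearby smooth curve $G^*=0$ of degree $d$ meets every $C_t$ transversally at smooth points outside the bent parts.

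The admissible forms of degree $d$ form a Zariski open, hence connected, set. We first move $G$ to $G^*$ in this set, keeping $C_+$ fixed. Then we move $C_+$ to $C_-$ as in Step 2, keeping $G^*$ fixed. Finally we move $G^*$ back to $G$. After reparametrization we obtain smooth families $F_t$, $G_t$.

\medskip
\noindent{\tt Step 4. The vector field.} We first solve
\begin{equation}\label{local}
(\partial_t+\xi)F_t=\alpha F_t,\qquad(\partial_t+\xi)G_t=\beta G_t
\end{equation}
over a neighborhood of each point of $[0,1]\times\PP^2$, with $\xi,\alpha,\beta$ locally Lipschitz and homogeneous. Choose there a nonvanishing smooth function $\lambda(t,z)$, homogeneous of degree $1$. It suffices to solve \eqref{local} on $\PP^2$ for $F_t/\lambda^D$ and $G_t/\lambda^d$, and to lift the field so that $(\partial_t+\xi)\lambda=0$.

Suppose first that $G_t$ vanishes at the point. If $F_t$ vanishes too, the two functions are local coordinates. Otherwise take $\lambda=F_t^{1/D}$; then the first function is constant and the second is part of a coordinate system. In both cases there is a solution with $\alpha=\beta=0$.

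Suppose now that $G_t\neq0$. The second equation just defines $\beta$. In the first one we may multiply $F_t$ by any nonvanishing smooth function. Away from the mobile lines we can therefore take $\xi=0$. At a point of a mobile line other than $P_v$ and $P_h$, there are coordinates $U,V$, depending smoothly on $t$, in which $F_t$ is $U$, $UV$ or $UV(U+V)$ up to such a factor. (At a triple point, the third branch has equation $c_1e_1+c_2e_2$, where $e_1,e_2$ are equations of the first two and $c_1,c_2$ are units. Take $U=c_1e_1$, $V=c_2e_2$.) We take the field with $(\partial_t+\xi)U=(\partial_t+\xi)V=0$.

At $P_v$ or $P_h$, up to such a factor, $F_t$ is a holomorphic function $H_t(p)$ with an ordinary singular point of constant multiplicity $\nu$ at $p=0$. Then $|\nabla H_t|\geqslant c|p|^{\nu-1}$ with $c>0$, and $\partial_tH_t$ vanishes to order at least $\nu$. So the field
$$\xi=-\partial_tH_t\,\overline{\nabla H_t}\,/\,|\nabla H_t|^2$$
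has bounded derivatives, and it satisfies $(\partial_t+\xi)H_t=0$.

A partition of unity on $[0,1]\times\PP^2$ now gives a global solution of \eqref{local}, with $\alpha=\beta=0$ near $\{G_t=0\}$. Replace $\xi$ by $\xi-(\beta/d)E_z$ and $\alpha$ by $\alpha-D\beta/d$.
\end{proof}

The converse needs only a homeomorphism.

\begin{prop}\label{winding}
Suppose that, for some $l\geqslant0$, a homeomorphism $h$ of $\C^3\times\C^l$ maps $Z_+\times\C^l$ onto $Z_-\times\C^l$. Then $\M$ halts.
\end{prop}

\begin{proof}
\noindent{\tt Step 1. Components.} The map $h$ permutes irreducible components, so it preserves their common intersection $\{0\}\times\C^l$. Outside this set, the points lying on two or more components form a disjoint union of connected sets, one over each singular point of $C_\pm$. Thus $h$ gives bijections between the components, and between the singular points, of $C_+$ and $C_-$. They preserve the number of branches of each component at each singular point.

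The numbers $a_k$, $b_k$, $2$ are distinct. So each of $A_k$, $B_k$, $Q$, $P_v$, $P_h$ corresponds to itself, vertical lines go to vertical lines, and horizontal lines go to horizontal lines. From now on we disregard $P_v$ and $P_h$.

By (K2), exactly three points lie on $Q$, on a vertical component and on a horizontal one: $(0,0)$, $(\infty,\infty)$ and $P_\pm$. Only the last is not on $A_1$. The line $x=0$ meets $Q$ in two points, and $x=\infty$ meets it in one. Hence $P_+$ goes to $P_-$, the line $y=q_+$ goes to $y=q_-$, and each boundary line and $x=1$ are preserved. Next, $y=r_k$ is the horizontal line through the point $A_k\cap\{x=1\}$. Also $x=2$ is the only vertical component which meets $B_k\cap\{y=r_k\}$, because $\omega^{b_k}\ne1$ for $\omega\in S$. So these lines are preserved too. Consequently fences go to fences of the same direction.

For $(x,y)\in\C^2$ with $x\ne x_0$ and $y\ne y_0$, apply $h$ to the point
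$$\bigl((1,(x-x_0)^{-1},(y-y_0)^{-1}),0\bigr)\in\C^3\times\C^l,$$
project to $\PP^2-\{P_v,P_h\}$, and apply $\psi$. We get a continuous map $g=(g_1,g_2)$. A point lies on a component of the first configuration if and only if its image lies on the corresponding component of the second. In particular $g$ takes values in $\C^2$.

\medskip
\noindent{\tt Step 2. Winding numbers.} Call a path $c\colon[0,1]\to\C$ a \emph{ray} if $c(0)=0$, $c(1)=1$ and $c(t)\neq0$ for $t>0$. Write $c=\zeta^\sigma$ on $(0,1]$, with $\sigma$ continuous and $\sigma(1)=0$. Choose $t_0$ such that $\operatorname{Im}\sigma>0$ on $(0,t_0]$, and close $\sigma|_{[t_0,1]}$ by the segment from $0$ to $\sigma(t_0)$. If $v$ is odd and $c$ avoids $\zeta^v$, let $W(c,v)$ be the winding number of this loop around $v$. It does not depend on $t_0$, and:
\begin{enumerate}
\item $W(c,v)=0$ for all but finitely many $v$;
\item $W(c,v)$ is invariant under homotopies of rays avoiding $\zeta^v$;
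\item $W(c^a,av)=W(c,v)$ if $a>0$ is odd and $c^a$ avoids $\zeta^{av}$;
\item if $c$ avoids $\zeta$, the continuous square root of $1-c/\zeta$ which starts at $1$ ends at $(-1)^\nu\sqrt{1-1/\zeta}$, where $\nu=\sum_{v\in1+N\Z}W(c,v)$.
\end{enumerate}
The first three properties are immediate. The last follows from the argument principle for $1-\zeta^{\sigma-1}$, since the principal root of $1-x/\zeta$ is continuous on $|x|\leqslant1$.

\medskip
\noindent{\tt Step 3. A finite component.} No fence has a positive real coordinate. So
$$c_L(t)=g_1(t,0),\qquad c_R(t)=g_1(2t,0)/2,\qquad c_k(t)=g_2(0,r_kt)/r_k$$
are rays which avoid $S$, $S$ and $S_k$ respectively. Since $g$ preserves $A_k$,
$$g_2(t,r_kt^{a_k})/r_k=g_1(t,r_kt^{a_k})^{a_k}.$$
Shrinking the first argument to $0$ and reparametrizing, we see that the left side is homotopic to $c_k$ through rays avoiding $S_k$. Shrinking the second argument, we see that $g_1(t,r_kt^{a_k})$ is homotopic to $c_L$ through rays avoiding $S$. The same reasoning applies to the path $(2t,r_kt^{b_k})$ in $B_k$. By (2) and (3),
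$$W(c_L,m/a_k)=W(c_k,m)=W(c_R,m/b_k)\qquad\text{for all }m\in\Omega_k.$$
Thus the function $v_L\mapsto W(c_L,v)$, $v_R\mapsto W(c_R,v)$ is constant on the components of $\Gamma$. By (1), it has finite support.

Finally, consider the path $\bigl(t,\kappa(1-\sqrt{1-t/\zeta})\bigr)$ in $Q$, from $(0,0)$ to $P_+$. Along it, $g_1$ is a ray homotopic to $c_L$ as above, and $1-g_2/\kappa$ is a continuous square root of $1-g_1/\zeta$. This root starts at $1$. It ends at $-\sqrt{1-1/\zeta}$, because $g(P_+)=P_-$. By (4), $W(c_L,v)\neq0$ for some $v\equiv1\pmod N$. The component of $v_L$ is then finite, and $\M$ halts by Proposition \ref{graph}.
\end{proof}

\section{Tangent Cones}

The first part of the next proposition is due to Sampaio \cite{S}. The second is close to the results on inner tangent cones in \cite{BL} and \cite{BFN}; we give a direct proof.

\begin{prop}\label{cones}
Let $X,X'\subset\C^{n+1}$ be defined by polynomials vanishing at $0$, with initial forms $T$, $T'$.
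\begin{enumerate}
\item If the germs are ambient equivalent by an $L$-bi-Lipschitz map, then an $L$-bi-Lipschitz homeomorphism of $\C^{n+1}$ fixing $0$ maps $\{T=0\}$ onto $\{T'=0\}$.
\item If the germs are inner equivalent and $T$, $T'$ are squarefree, then $\{T=0\}$ and $\{T'=0\}$ are homeomorphic.
\end{enumerate}
\end{prop}

\begin{proof}
Let $h$ be the equivalence. Put $h_j(p)=jh(p/j)$, $X_j=jX$ and $X_j'=jX'$. Suitable equations of $X_j$ converge to $T$, so $X_j$ converges to $\{T=0\}$ as a closed set, by Hurwitz's theorem. The same holds for $X_j'$. Part (1) follows from the Arzel\`a--Ascoli theorem.

For (2) we use the following bound \cite[Chapter 4]{YC}. A connected semialgebraic set contained in a ball of radius $\rho$ has inner diameter at most $c\rho$, where $c$ depends only on the ambient dimension and on the number and degrees of the defining polynomials. Together with the topological conic structure, this gives $d_X(p,0)\leqslant c|p|$ near $0$. Hence $|h_j(p)|\leqslant c'|p|$, and similarly for $h_j^{-1}$.

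We claim that \emph{if $p_j,q_j\in X_j$ have the same limit $p$, then $d_{X_j}(p_j,q_j)\to0$.} In suitable linear coordinates, take an arbitrarily small polydisc $\Delta'\times\Delta$, centered at $p=(p',p'')$, on which $T$ is a unit times a Weierstrass polynomial $P$. For large $j$, the set $X_j\cap(\Delta'\times\Delta)$ is defined by a monic polynomial $P_j$ in the last variable, with coefficients holomorphic on $\Delta'$ and roots in $\Delta$, and $P_j\to P$. By the bound above, it is enough to show that this set is connected for large $j$.

If not, for infinitely many $j$ we have $P_j=P_j^1P_j^2$, where the factors are monic of positive degree and their resultant has no zeros on $\Delta'$. Their coefficients are bounded. Passing to a subsequence, we get $P=P^1P^2$. The resultant of $P^1$ and $P^2$ vanishes at $p'$, because $p''$ is the only root of $P$ over $p'$. By Hurwitz's theorem it vanishes identically. This is impossible, as $T$ is squarefree. The claim follows, and it holds for $X'$ as well.

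Pass to a subsequence for which the graphs of the $h_j$ converge to a closed subset of $\{T=0\}\times\{T'=0\}$. By the bounds on $h_j$ and $h_j^{-1}$, both projections of this subset are proper and surjective. By the claim and the Lipschitz inequalities, both are injective. So it is the graph of a homeomorphism.
\end{proof}

\section{Main Results}

\begin{teor}\label{main1}
Let $n\geqslant3$. From a machine $\M$ one can compute two hypersurfaces $X_+,X_-\subset\C^{n+1}$, with isolated singularities at $0$, for which the following are equivalent:
\begin{enumerate}
\item $\M$ halts;
\item $(X_+,0)$ and $(X_-,0)$ are ambient equivalent;
\item $(X_+,0)$ and $(X_-,0)$ are outer equivalent;
\item $(X_+,0)$ and $(X_-,0)$ are inner equivalent.
\end{enumerate}
In particular, each of the three equivalence relations is undecidable for isolated hypersurface singularities of dimension $n$.
\end{teor}

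\begin{proof}
Let $l=n-2$ and $d=D+l+1$, and let $G$ be admissible of degree $d$. Define $X_\pm\subset\C^3\times\C^l$ by
\begin{equation}\label{first}
f_\pm=T_\pm+G(z)+w_1^d+\dots+w_l^d,\qquad T_\pm=w_1\cdots w_l\,F_\pm(z).
\end{equation}
At a singular point of $X_\pm$, Euler's identity gives $T_\pm=0$. Then $w_i\,\partial f_\pm/\partial w_i=T_\pm+dw_i^d$ gives $w=0$. So $\nabla G=0$ and $z=0$. Thus the singularity is isolated.

\medskip
\noindent$(1)\Rightarrow(2)$. Define $f_t$ by \eqref{first} with the functions $F_t$, $G_t$ of Proposition \ref{isotopy}. It extends across $z=0$ as a $C^1$ function. Let $E$ be the Euler field of $\C^{n+1}$. On the set $z\neq0$ we have
\begin{equation}\label{radial}
(\partial_t+\xi+\alpha E)f_t=d\,\alpha f_t.
\end{equation}
On the set $w_i\neq0$ put
$$\theta_i=\frac{\alpha G_t}{Dw_i^d},\qquad\eta_i=\xi-\frac{\alpha}{D}E_z+\theta_i\,(w_i\partial_{w_i}+E).$$
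A direct computation gives $(\partial_t+\eta_i)f_t=d\,\theta_if_t$. The field $\eta_i$ is locally Lipschitz on $w_i\neq0$, including the points with $z=0$, because $\xi$, $\alpha E_z$ and $\alpha G_t$ are homogeneous in $z$ of degree at least $1$. All these fields are homogeneous of degree $1$. We glue them by a partition of unity on the unit sphere and apply Proposition \ref{flow}.

\medskip
\noindent$(4)\Rightarrow(1)$. The initial forms $T_\pm$ are squarefree. By Proposition \ref{cones} there is a homeomorphism $\{T_+=0\}\to\{T_-=0\}$. The irreducible components of these sets are the hyperplanes $w_i=0$ and the cylinders over the components of $Z_\pm$. If we omit one hyperplane $w_i=0$, the remaining components intersect in a line. If we omit one cylinder, they intersect in a point. So the homeomorphism permutes the hyperplanes $w_i=0$, and it takes cylinders to cylinders. It therefore restricts to a homeomorphism of $\C^3=\{w=0\}$ which maps $Z_+$ onto $Z_-$. By Proposition \ref{winding}, $\M$ halts.

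The implications $(2)\Rightarrow(3)\Rightarrow(4)$ always hold.
\end{proof}

\begin{teor}\label{main2}
For $n\geqslant5$, the hypersurfaces in Theorem \ref{main1} can be chosen of the form $X_\pm=\{\Phi+\Psi_\pm=0\}$, where $\Phi$ is weighted homogeneous with an isolated singularity and $\Psi_\pm$ have higher weight than $\Phi$.
\end{teor}

\noindent{\bf Remark.} The family $\Phi+(1-t)\Psi_++t\Psi_-$ is semi-weighted homogeneous, so it has isolated singularities with constant Milnor number. By \cite{LR}, its embedded topological type is constant.

\begin{proof}[Proof of Theorem \ref{main2}]
Let $l=n-4$, $e=3D$ and $d=e+1$, and let $G$ be admissible of degree $d$. In the variables $(z,u,w,s)\in\C^3\times\C\times\C\times\C^l$, put
$$\Phi=s_1^e+\dots+s_l^e+u^{e-1}w+uw^{8d}+G(z),\qquad\Psi_\pm=u^{2D}F_\pm(z).$$
The polynomial $\Phi$ is a sum of isolated singularities in separate variables. It has weight $1$ for positive weights such that $z$ has weight $1/d$, $w$ has weight $b<1/(8d)$, and $u$ has weight $(1-b)/(e-1)$. Put
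$$\omega=\frac{2D}{e-1}+\frac Dd=1+\frac{D+1}{(e-1)d}>1+\frac1{3d}.$$
The weight of $\Psi_\pm$ is greater than $\omega-b$, hence greater than $1$.

\medskip
\noindent$(4)\Rightarrow(1)$. The initial form of $\Phi+\Psi_\pm$ is
$$T=s_1^e+\dots+s_l^e+u^{2D}H,\qquad H=F_\pm(z)+u^{D-1}w.$$
Its critical locus is $Y=\{s=0,\ u=0\}=\C^3\times\C$, so $T$ is squarefree. The polynomial $H$ is prime to $u$. It is squarefree, since $\partial H/\partial w=u^{D-1}$.

For $p\in\{T=0\}$, let $M_p$ be the Milnor fiber of $T$ at $p$. It is contractible if $p\notin Y$. If $p\in Y$, let $M_p'$ be the Milnor fiber of $u^{2D}H$. The Thom--Sebastiani theorem \cite{Sa} gives
$$\widetilde H^i(M_p;\C)\cong V^{\otimes l}\otimes\widetilde H^{i-l}(M_p';\C),$$
compatibly with monodromy, where the eigenvalues on $V$ are the $e$-th roots of unity other than $1$. In particular $\widetilde H^i(M_p;\C)=0$ for $i<l$. Let $\iota(p)$ be the dimension of the monodromy invariant part of $H^l(M_p;\C)$. By the Wang sequence, the $l$-th Betti number of the complement of $\{T=0\}$ in a small sphere around $p$ is $\iota(p)$ if $l>1$, and $\iota(p)+1$ if $l=1$. By Alexander duality, $\iota(p)$ is therefore determined by the local homology of $\{T=0\}$ at $p$.

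Recall that the number of components of a Milnor fiber is the greatest common divisor of the multiplicities of the local branches, and that the monodromy permutes them cyclically. Let $p\in Y$. If $F_\pm(p)=0$, then $u^{2D}H$ has a reduced branch at $p$. So $M'_p$ is connected and $\iota(p)=0$. If $F_\pm(p)\ne0$, then $M'_p$ has $2D$ components. A $D$-th root of unity other than $1$ is then an eigenvalue on $\widetilde H^0(M_p';\C)$, and its inverse is a product of $l$ eigenvalues of $V$. So $\iota(p)>0$.

Thus $\{\iota>0\}=Y-(Z_\pm\times\C)$, and the closure of this set is $Y$. The homeomorphism given by Proposition \ref{cones} therefore restricts to a homeomorphism of $\C^3\times\C$ which maps $Z_+\times\C$ onto $Z_-\times\C$. By Proposition \ref{winding}, $\M$ halts.

\medskip
\noindent$(1)\Rightarrow(2)$. Define $f=f_t$ by substituting the functions $F_t$, $G_t$ of Proposition \ref{isotopy} in $\Phi+\Psi_\pm$. Put $\Psi=u^{2D}F_t$, so that
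$$(\partial_t+\xi)f=\alpha\Psi.$$
We work in a small ball around $0$, at points with $z\neq0$. Let $\rho=|(z,u,s)|$. The sign $\lesssim$ denotes an inequality up to a constant independent of $t$ and of the point, and $\nabla$ is the real derivative in all space variables. We look for a locally Lipschitz field $\eta$ such that
\begin{equation}\label{goal}
|\eta|\lesssim\rho,\qquad|\nabla\eta|\lesssim1,\qquad|\eta f+\alpha\Psi|\lesssim|f|.
\end{equation}
Since $\{z=0\}$ has real codimension $6$, the field $\xi+\eta$ then extends to a Lipschitz field on the ball, and Proposition \ref{flow} applies.

Our fields will vanish wherever $\alpha$ does. So we need estimates only on a neighborhood of the support of $\alpha$, and there we may assume $|G_t|\gtrsim|z|^d$.

Let $V_1,V_2,\dots$ be the fields $E_z$, $u\partial_u$, $u\partial_w$, $s_1\partial_{s_1},\dots,s_l\partial_{s_l}$. They are linear and of size $\lesssim\rho$. Let $g$ be the vector with entries $g_0=f$ and $g_i=V_if$. For a function $\epsilon$ put
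$$c_i=-\epsilon\,\overline{g_i}/|g|^2,\qquad\eta[\epsilon]=\sum_{i\geqslant1}c_iV_i.$$
Then $\eta[\epsilon]f+\epsilon=-c_0f$. If
\begin{equation}\label{kuo}
\frac{|\epsilon|}{|g|}\lesssim1,\qquad\frac{|\nabla\epsilon|}{|g|}+\frac{|\epsilon|\,|\nabla g|}{|g|^2}\lesssim\frac1\rho,
\end{equation}
then $c_0$ is bounded and $\eta[\epsilon]$ satisfies the first two conditions of \eqref{goal}.

Let $\Lambda=|s|^e+|u|^e+|u^{e-1}w|+|uw^{8d}|+|z|^d$. We have
\begin{equation}\label{est}
\Lambda\lesssim|g|+|\Psi|,\qquad|u|\,|\nabla g|\lesssim\Lambda+|u|^{2D}\rho^D.
\end{equation}
Indeed, $s_i^e$, $G_t$, $u^{e-1}w$ and $uw^{8d}$ are linear combinations of $\Psi$ and the entries of $g$. If $|u|\leqslant|w|$, then $|u|^e\leqslant|u^{e-1}w|$; otherwise $u\partial_wf=u^e(1+o(1))$. This proves the first inequality. For the second, differentiate each term. Use $|u||s|^{e-1}\leqslant|u|^e+|s|^e$, $|u||z|^{d-1}\leqslant|u|^d+|z|^d$, and $|u|^{1+i}|w|^{8d-i}\leqslant|uw^{8d}|+|u|^e$ for $i=1,2$.

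For a small $\delta>0$, chosen below, we consider two overlapping regions.

\medskip
\noindent{\tt Case 1.} \emph{Either $|z|<2\delta\rho$ or $|w|^4>\rho$.} We claim that
\begin{equation}\label{dom}
|u|^{2D-1}\rho^{D+1}\lesssim\Lambda\lesssim|g|.
\end{equation}
If $|z|<2\delta\rho$, then $\Lambda\gtrsim\rho^e$ and $|\Psi|\lesssim\delta^D\rho^e$, with constants independent of $\delta\leqslant1/4$. We fix $\delta$ so small that \eqref{est} gives \eqref{dom}. If $|z|\geqslant2\delta\rho$ and $|w|^4>\rho$, put $\tau=(2D-1)/(e-1)$. Since $D\geqslant3$,
$$\Lambda\gtrsim|u|^{e-1}\rho^{1/4}+\rho^d\geqslant\bigl(|u|^{e-1}\rho^{1/4}\bigr)^\tau\rho^{d(1-\tau)}\geqslant|u|^{2D-1}\rho^{D+11/12}.$$
So $|\Psi|\lesssim\rho^{1/12}\Lambda$, and \eqref{dom} follows again in a small ball.

The function $\epsilon=\alpha\Psi$ satisfies $|\epsilon|\lesssim|u|^{2D}\rho^D$ and $|\nabla\epsilon|\lesssim|u|^{2D-1}\rho^D$. With \eqref{est} and \eqref{dom}, this gives \eqref{kuo}. So $\eta[\alpha\Psi]$ satisfies \eqref{goal} in this region.

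\medskip
\noindent{\tt Case 2.} \emph{$|z|>\delta\rho$ and $|w|^4<2\rho$.} Put
$$E'=\frac1dE_z+\frac1{e-1}u\partial_u+\frac1e\sum_is_i\partial_{s_i},\qquad\theta=\frac{\alpha}{1-\omega}.$$
Then
\begin{equation}\label{euler}
E'f=f+(\omega-1)\Psi-\frac{e-2}{e-1}\,uw^{8d}.
\end{equation}
Hence $\theta E'f+\alpha\Psi=\theta f+\epsilon$, where $\epsilon=-\frac{e-2}{e-1}\theta uw^{8d}$. Here $|\nabla\theta|\lesssim1/\rho$ and $|w|^{8d}\lesssim\rho^{2d}$, so $|\epsilon|\lesssim\rho^{2d+1}$ and $|\nabla\epsilon|\lesssim\rho^{2d}$. By \eqref{euler}, $|\Psi|\lesssim|g|+\rho^{2d+1}$. Then \eqref{est} gives $|g|\gtrsim\rho^d$. As $\nabla g$ is bounded, \eqref{kuo} holds. So $\theta E'+\eta[\epsilon]$ satisfies \eqref{goal} in this region.

\medskip
We glue the two fields with a cutoff function of the form $\chi_1(|z|/\rho)\,\chi_2(|w|^4/\rho)$. Its derivative is $\lesssim1/\rho$, so \eqref{goal} is preserved.
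\end{proof}

\begin{cor}
Let $n\geqslant3$. Suppose that an algorithm assigns a finite word to each polynomial defining an isolated singularity in $\C^{n+1}$, and that ambient equivalent germs receive the same word. Then there are two germs which receive the same word and are not inner equivalent. For $n\geqslant5$ they can be found in one $\mu$-constant family.
\end{cor}

\begin{proof}
Otherwise, comparing the words of $X_+$ and $X_-$ would decide whether $\M$ halts.
\end{proof}

\section{Example: Superisolated Surfaces}

For plane curves, ambient equivalence can be decided from Puiseux expansions \cite{PT}, \cite{NP1}. For superisolated surfaces, the inner geometry is given by the combinatorial type of the tangent cone \cite{NP2}. Their ambient geometry behaves quite differently.

\begin{teor}\label{surfaces}
Let $G$ be admissible of degree $D+1$. The isolated singularities
$$X_\pm=\{z\in\C^3 : F_\pm(z)+G(z)=0\}$$
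are ambient equivalent if and only if $\M$ halts. Hence ambient equivalence of isolated hypersurface singularities of dimension $n\geqslant1$ is decidable only for $n=1$.
\end{teor}

\begin{proof}
At a singular point of $X_\pm$, Euler's identity gives $F_\pm=G=0$, and transversality gives $z=0$. If $\M$ halts, the identity \eqref{radial} holds with $l=0$, and Proposition \ref{flow} applies to $\xi+\alpha E_z$. The converse follows from Propositions \ref{cones}(1) and \ref{winding}.
\end{proof}

\begin{cor}
There is no computable integer valued function $L(f,f')$ such that any two ambient equivalent isolated singularities $\{f=0\}$, $\{f'=0\}$ in $\C^3$ are equivalent by an $L(f,f')$-bi-Lipschitz map.
\end{cor}

\begin{proof}
Suppose that there is one, and let $L$ be its value on the pair of Theorem \ref{surfaces}. By Propositions \ref{cones} and \ref{winding}, $\M$ halts if and only if some $L$-bi-Lipschitz homeomorphism of $\C^3$ fixes $0$ and maps $Z_+$ onto $Z_-$.

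For each $k$ consider the following first order statement about points of $\C^3$, with $p_0=q_0=0$: for all $p_1,\dots,p_k$, $q_{k+1},\dots,q_{2k}$ there exist $q_1,\dots,q_k$, $p_{k+1},\dots,p_{2k}$ such that, for all $i,j$,
$$L^{-1}|p_i-p_j|\leqslant|q_i-q_j|\leqslant L|p_i-p_j|,\qquad p_i\in Z_+\Leftrightarrow q_i\in Z_-.$$
If the homeomorphism exists, all these statements are true. The converse follows by a diagonal argument, applied to sequences which are dense in $\C^3$ and contain dense subsets of $Z_+$ and $Z_-$.

Now run $\M$ and, in parallel, test the statements one by one. Either $\M$ halts, or we find a false statement and know that it never will. This contradicts Minsky's theorem.
\end{proof}

\end{document}
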